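# Slow solitons and delta impurities for all time, and the stability of NLS multi-solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for all positive times, the outcome of the collision of a slow soliton of the cubic Schrödinger equation with a weak impurity $q\delta_0$. Outside exponentially thin windows of velocities, the soliton is transmitted if $v^2>q(1-q)$ and reflected otherwise. The radiation and the loss of speed are $O(e^{-c/\sqrt{v^2+|q|}})$. Control for all time comes from a new monotonicity formula in which the solution selects its own cutoff. The same formula proves $H^1$ orbital stability of multi-solitons for every mass-subcritical pure power in every dimension, under an explicit condition on the relative speeds.

## 1. Introduction

### 1.1 Background

Consider
$$iu_t+\tfrac12u_{xx}-q\delta_0u+|u|^2u=0,\tag{1}$$
and write $S_{a,v}=e^{iv(x-a)}\operatorname{sech}(x-a)$. Let $u(0)=S_{a_0,v_0}$, with $\varepsilon=(v_0^2+|q|)^{1/2}$ small. Holmer and Zworski [HZ], building on [FGJS], showed that $u$ stays $O(|q|^{1-3\eta})$-close to a soliton moving with the Hamiltonian $\frac12(v^2+q\operatorname{sech}^2a)$, up to the Ehrenfest time $\eta\varepsilon^{-1}\log(1/|q|)$.

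This leaves the outcome of the collision open. Conservation laws alone allow the whole kinetic energy to be radiated, and capture by an attractive impurity is observed numerically [GHW]. The closest results on longer time scales are the following.

- Bambusi and Maspero [BM] show that the mechanical energy of a soliton in a weak potential is almost conserved for polynomially long times. They work in dimension three, with a Schwartz potential and no threshold resonance, so (1) is not covered.
- Cuccagna and Maeda [CM] obtain asymptotics in dimension three when the potential perturbs the motion only weakly.
- Deift and Park [DP] treat (1) with even data by integrability. The soliton is then at rest on the impurity.
- Caliaro and Noja [CN] show by compactness that a sufficiently slow soliton stays on one side of a fixed repulsive potential. This gives neither the threshold nor the outgoing velocity.

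After the collision, one must show that radiation between the soliton and the impurity never destabilizes the motion. The same difficulty arises for multi-solitons of
$$iu_t+\tfrac12\Delta u+|u|^{p-1}u=0,\qquad x\in\mathbb R^d,\quad 1<p<1+4/d.\tag{2}$$
Multi-solitons were constructed in [MM]. Martel, Merle and Tsai [MMT] proved $H^1$ stability in dimensions $d\le3$, assuming a lower bound on the relative speeds and a nonlinearity that is flat at zero. Flatness excludes the pure powers (2). Other stability results use integrability [KT], or spectral assumptions and localized perturbations [P, RSS]. The problem is described as essentially open in [LW].

### 1.2 Results

In Theorems A and B, the constants $c_0\in(0,1]$, $\varepsilon_0$ and $C$ are absolute, and
$$\zeta=e^{-c_0/\varepsilon}.$$

**Theorem A (dynamics for all time).** Let $u$ solve (1) with $u(0)=S_{a_0,v_0}$, where $a_0\in\mathbb R$ and $0<\varepsilon=(v_0^2+|q|)^{1/2}\le\varepsilon_0$. Put
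$$\mathcal E=v_0^2+q\operatorname{sech}^2a_0,\qquad \alpha=|q|\operatorname{sech}a_0+\zeta .$$
Assume that $\mathcal E>0$ and
$$\nu:=\min\{\mathcal E,\ |\mathcal E-q(1-q)|\}^{1/2}\ge\alpha^{3/5}.$$
Define
$$\alpha_*=\alpha\Big(\frac\varepsilon\nu\log\frac1\alpha\Big)^{1/2},\qquad
v_\infty=\begin{cases}\operatorname{sgn}(v_0)\sqrt{\mathcal E},&\mathcal E>q(1-q),\\ \operatorname{sgn}(a_0)\sqrt{\mathcal E},&\mathcal E<q(1-q).\end{cases}$$
Then there are functions $a(t),v(t),\gamma(t)$ such that for all $t\ge0$
$$\|u(t)-e^{i\gamma}S_{a,v}\|_{H^1}+|v^2+q\operatorname{sech}^2a-\mathcal E|^{1/2}\le C\big(|q|\operatorname{sech}a+\alpha_*\big).$$
Moreover, there is a finite $T$ such that for all $t>T$
$$\|u(t)-e^{i\gamma}S_{a,v_\infty}\|_{H^1}+|\dot a-v_\infty|\le C\alpha_*.$$

Since $\nu\le\varepsilon$ and $\varepsilon\log(1/\alpha)\le1$, we have $\alpha\le\alpha_*\le\alpha\nu^{-1/2}\le\alpha^{7/10}$.

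For example, take $q>0$, $v_0=0$ and $a_0\neq0$ fixed, as in [HZ]. The error is then $O(q\sqrt{\log(1/q)})$ for all time. For a soliton arriving from far away, the final error is exponentially small.

**Corollary (the collision).** Let $\varepsilon=(v_0^2+|q|)^{1/2}\le\varepsilon_0$, $a_0\le-1/\varepsilon$ and $v_0>0$. Suppose that $v_0^2\ge\zeta$ and $|v_0^2-q(1-q)|\ge\zeta$. Then for all large $t$
$$\|u(t)-e^{i\gamma(t)}S_{a(t),\pm v_0}\|_{H^1}+|\dot a(t)\mp v_0|\le C\zeta^{3/4}.$$
The upper sign holds if $v_0^2>q(1-q)$, and the lower sign otherwise.

Indeed, here $\alpha\le2\zeta$, $|\mathcal E-v_0^2|\le\zeta^2$ and $\nu^2\ge\zeta/2$.

Thus the critical velocity of a repulsive impurity is $\sqrt{q(1-q)}$, up to an exponentially small error. An attractive impurity can capture only exponentially slow solitons.

The next theorem includes trapped orbits. For $z=(a,v,\mu)$ put $S_z=e^{iv(x-a)}\mu\operatorname{sech}(\mu(x-a))$.

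**Theorem B (exponentially long times).** Let $0<\varepsilon\le\varepsilon_0$ and $|q|\le\varepsilon^2$. On $\{z\in\mathbb R^3:|v|,|\mu-1|<4\varepsilon\}$ there are an analytic family $U(z)\in H^1$, a vector field $X$ and a function $h$, with
$$\|U(z)-S_z\|_{H^1}\le C|q|(\operatorname{sech}a+\zeta),\qquad h(a,v,1)=v^2+q\operatorname{sech}^2a+O(q^2),$$
that have the following property. Suppose $u$ solves (1) and
$$\|u(0)-U(a_0,v_0,1)\|_{H^1}\le\alpha,\qquad |v_0|\le2\varepsilon,\qquad\zeta\le\alpha\le\varepsilon^{3/2}.$$
Then for $0\le t\le\alpha^{-2/3}$ we have $u=e^{i\gamma}(U(z)+w)$, where
$$\|w\|_{L^2}^2+|\dot z-X(z)|\le C\alpha^2,\qquad \|w\|_{H^1}^2+|h(z(t))-h(z(0))|\le C\alpha^2(1+\varepsilon t).$$

The field $X$ is a small correction of Newton's equations; see (15). With $\alpha=\zeta$, the errors are exponentially small for an exponentially long time.

For the last theorem, let $Q_\omega$ be the positive radial decaying solution of $-\frac12\Delta Q+\omega Q=Q^p$.

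**Theorem C (multi-solitons).** Let $d\ge1$, $1<p<1+4/d$ and $K\ge2$. Let $\omega_k>0$ and $v_k\in\mathbb R^d$, $1\le k\le K$, satisfy
$$\tfrac12|v_k-v_l|^2>|\omega_k-\omega_l|\qquad(k\ne l).\tag{3}$$
There are $C,C_1,\alpha_0>0$ with the following property. Let $0<\alpha\le\alpha_0$. Suppose the points $x_k^0$ satisfy, for some real numbers $c_k$,
$$(v_k-v_l)\cdot x_k^0+c_k-c_l\ge C_1\log(1/\alpha)\qquad(k\ne l).\tag{4}$$
If $u$ solves (2) and
$$\Big\|u(0)-\sum_ke^{i\gamma_k^0+iv_k\cdot x}Q_{\omega_k}(x-x_k^0)\Big\|_{H^1}\le\alpha,$$
then there are $C^1$ functions $x_k,\gamma_k$ such that for all $t\ge0$
$$\Big\|u(t)-\sum_ke^{i\gamma_k(t)+iv_k\cdot x}Q_{\omega_k}(x-x_k(t))\Big\|_{H^1}+\sum_k|\dot x_k(t)-v_k|\le C\alpha.$$

Condition (4) says that the solitons are separated and outgoing. In dimension one it holds when they are far apart and ordered by velocity. In any dimension it holds for $x_k^0=y_k+t_0v_k$ with $t_0$ large, on taking $c_k=-t_0|v_k|^2/2$. Hence every multi-soliton of (2) satisfying (3) is orbitally stable forward in time. For equal frequencies, (3) only asks that the velocities be distinct.

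**What is not proved.** We do not remove (3). We prove neither a lower bound on the radiation nor asymptotic stability. For trapped orbits, exponentially long times require data exponentially close to the family $U$.

### 1.3 Method

Localized momentum is almost monotone, except for the negative pressure of the focusing nonlinearity on the transition region of the cutoff [MMT]. We choose the position of that region at each time by maximizing a penalized virial functional. Maximality forces the region to carry little mass, which makes the pressure integrable in time. It also makes every jump of the maximizer go in the favourable direction. This is inspired by sup-convolutions and by Graf's convex function in $N$-body scattering [G].

The family $U$ is built by an optimally truncated iteration, in the tradition of [Nei, Ma]. To stay near it we construct an almost conserved $L^2$ norm for the radiation, using the superadiabatic iteration of [JP, Nen]. No decay estimate for the linearized flow is used.

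### 1.4 Notation and standard facts

Write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, $\rho=|u|^2$ and $\mathbf j=\operatorname{Im}(\bar u\nabla u)$. Equations (1) and (2) are globally well posed in $H^1$ [C, GHW]. They conserve
$$M(u)=\int\rho,\qquad E(u)=\tfrac12\int|\nabla u|^2-\tfrac2{p+1}\int|u|^{p+1}+q|u(0)|^2,$$
where $p=3$ for (1), and the last term is absent for (2).

We use Weinstein's coercivity estimate [W, K]. The Hessian of the free action $E+\omega M$ at $Q=Q_\omega$, evaluated on $f\in H^1$, is at least
$$c\|f\|_{H^1}^2-C\big(\langle f,Q\rangle^2+\langle f,iQ\rangle^2+|\langle f,\nabla Q\rangle|^2\big).\tag{5}$$
For $Q=\operatorname{sech}$, this Hessian is also coercive in $H^1$ on the symplectic orthogonal complement of the tangent space to $\{e^{i\gamma}S_z\}$ [HZ, §4].

## 2. A monotonicity formula with adaptive cutoffs

Let $u$ solve (1) or (2) on $[0,T]$, with $\|u(t)\|_{H^1}\le B$. Let $A=(A_1,\dots,A_K)$, where
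$$A_k(t,x)=\xi_k\cdot x-\tau_kt+c_k,\qquad|\xi_k|,|\tau_k|\le B.$$
Let $D(t)=D_0+\kappa t$ with $0<\kappa\le1$. Define the cells and the corridor between them by
$$\Omega_k(t)=\{x:A_k-A_l>D(t)\text{ for all }l\neq k\},\qquad\Gamma(t)=\mathbb R^d\setminus\bigcup_k\Omega_k(t).$$
For (1), assume that the origin always lies in a fixed cell $\Omega_k(t)$ with $\xi_k=0$.

Call $\phi=(\phi_k)$ *admissible at time $t$* if $\phi_k\ge0$, $\sum\phi_k=1$, and $\phi_k=1$ on $\Omega_k(t)$. Put
$$\mathcal J(t,\phi)=\sum_k\int\phi_k\,(\xi_k\cdot\mathbf j-\tau_k\rho)(t,x)\,dx,\qquad\theta=\frac{p-1}{2(p+3)}\in(0,\tfrac12).$$

**Lemma 1.** Suppose that, for some constants $m_k$ and $m\in(0,1]$,
$$\|u(t)\|_{H^1(\Gamma(t))}^2+\sum_k\Big|\int_{\Omega_k(t)}\rho(t)-m_k\Big|\le m\qquad(0\le t\le T).\tag{6}$$
If $D_0\ge D_*$, there are admissible partitions $\phi^t$ such that
$$\mathcal J(t,\phi^t)\ge\mathcal J(0,\phi^0)-C\kappa^{-1}mD_0^{-\theta}\qquad(0\le t\le T).$$
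The constants $C$ and $D_*$ depend only on $d,p,K,B$.

*Proof.* Put $\ell=D^{1/2}$ and $L=D^{1-\theta}$, so that $1\ll\ell\ll L\ll D$.

**Step 1: the functional.** For $y\in\mathbb R^K$, let $\operatorname{gap}(y)$ be the largest coordinate minus the second largest. Fix an even function $0\le\chi\in C_c^\infty((-1,1)^K)$ of integral one, and set
$$F(y,\ell)=\int\max_k(y_k+\ell y_k')\,\chi(y')\,dy'.$$
This function is smooth for $\ell>0$ and jointly convex in $(y,\ell)$. It equals $\max y_k$ where $\operatorname{gap}(y)>2\ell$, and
$$|F-\max y_k|\le\ell,\qquad|\partial_\ell F|\le1,\qquad|\partial_y^nF|\le C_n\ell^{1-n}\quad(n\ge1).$$

For $b\in\mathbb R^K$ let $\Phi(t,x,b)=F(A(t,x)+b,\ell(t))$. If $|b|_\infty\le L(t)$, the functions $\partial_{b_k}\Phi$ form an admissible partition.

The integral $\int\Phi\rho$ may diverge, so we replace it by
$$I(t,b)=\int\big(\Phi(0,x,b)-\Phi(0,x,0)\big)\rho(0)\,dx+\int_0^t\!\!\int(\Phi_t\rho+\nabla\Phi\cdot\mathbf j)\,dx\,ds.$$
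The continuity equation gives
$$I(t,b)-I(t,b')=\int\big(\Phi(t,x,b)-\Phi(t,x,b')\big)\rho(t)\,dx.$$

Define
$$\Psi(t,b)=I(t,b)-\sum_km_kb_k-\frac{m|b|^2}{L(t)},$$
and let $b^t$ be any maximizer of $\Psi(t,\cdot)$ on the cube $|b|_\infty\le L(t)$. No regularity of $t\mapsto b^t$ will be needed. By (6), $|\partial_{b_k}I-m_k|\le m$ on this cube. Hence
$$|b^t|_\infty\le L(t)/2.\tag{7}$$
We take $\phi_k^t=\partial_{b_k}\Phi(t,\cdot,b^t)$.

**Step 2: the transition region carries little mass.** Fix $t$. Put $r=20\ell$ and $y=A(t,x)+b^t$. By (7), the points $b^t\pm re_k$ lie in the cube. Maximality gives
$$\int\big[F(y+re_k,\ell)+F(y-re_k,\ell)-2F(y,\ell)\big]\rho(t)\,dx\le\frac{2mr^2}L.$$
The bracket is nonnegative by convexity. If $\operatorname{gap}(y)\le5\ell$ and $y_k$ is a largest coordinate, it is at least $20\ell-5\ell-4\ell$. Summing over $k$, we obtain
$$\int_{\{\operatorname{gap}(A(t,x)+b^t)\le5\ell\}}\rho(t)\,dx\le Cm\ell/L.\tag{8}$$

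Choose $0\le\psi(x)\le1$ supported in the set in (8), equal to one where the gap is at most $3\ell$, and with $|\partial^n\psi|\le C_n\ell^{-n}$. This is possible because the gap is Lipschitz in $x$.

Let $I_t=[t-1,t+1]\cap[0,T]$. For $s\in I_t$ we have
$$W_s:=\{x:\operatorname{gap}(A(s,x)+b^t)\le2\ell(s)\}\subset\{\psi=1\},\qquad\operatorname{supp}\psi\subset\Gamma(s).$$
In particular $\psi$ vanishes near the impurity, if there is one. The function $f=\psi u$ solves
$$if_s+\tfrac12\Delta f=-|u|^{p-1}f+\nabla\psi\cdot\nabla u+\tfrac12(\Delta\psi)u.$$
By (6), the last two terms are $O(m^{1/2}/\ell)$ in $L^2$.

Let $\varrho=\frac{4(p+1)}{d(p-1)}$. Then $\varrho>p+1$, and $(\varrho,p+1)$ is Strichartz admissible. On a time interval of length $\eta$,
$$\big\||u|^{p-1}f\big\|_{L^{\varrho'}L^{(p+1)'}}\le C\eta^{1-2/\varrho}B^{p-1}\|f\|_{L^\varrho L^{p+1}}.$$
Apply the Strichartz estimates on a bounded number of short intervals, starting from (8). This gives
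$$\|f\|^2_{L^\varrho(I_t;L^{p+1})}\le Cm(\ell/L+\ell^{-2})\le Cm\ell/L.$$
Consequently
$$\int_{I_t}\int_{W_s}|u|^{p+1}\,dx\,ds\le C(m\ell/L)^{(p+1)/2}.\tag{9}$$

**Step 3: the virial identity with $b=b^t$ frozen.** The localized virial identity is
$$\partial_s^2I=\int\Big[\Phi_{ss}\rho+2\nabla\Phi_s\cdot\mathbf j+\nabla^2\Phi(\nabla u,\nabla\bar u)\Big]-\frac14\int\rho\,\Delta^2\Phi-\frac{p-1}{p+1}\int|u|^{p+1}\Delta\Phi.$$
The impurity does not contribute, since $\nabla\Phi=0$ near it. All integrands vanish outside $W_s$.

The bracket is the space-time Hessian of $\Phi$, as a Hermitian form, evaluated on the vector $(u,-i\nabla u)$. Since $F$ is convex and $A$ is affine, the bracket is at least
$$\ell''(\partial_\ell F)\rho\ge-CD^{-3/2}\rho.$$
Also $|\Delta^2\Phi|\le CD^{-3/2}$ and $|\Delta\Phi|\le CD^{-1/2}$. The second time derivative of the penalty in $\Psi$ is $O(mD^{-1-\theta})$.

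By (6) and (9), the negative part of $\partial_s^2\Psi$ therefore satisfies
$$\begin{aligned}e(t):=\int_{I_t}\big(\partial_s^2\Psi(s,b^t)\big)_-\,ds&\le Cm\Big(D^{-3/2}+D^{-1-\theta}+D^{-\frac12-(\frac12-\theta)\frac{p+1}2}\Big)\\&\le CmD(t)^{-1-\theta}.\end{aligned}$$
The last step is the choice of $\theta$.

**Step 4: comparison of maximizers.** Put $G(t)=\Psi(t,b^t)$ and $g(t)=(\partial_t\Psi)(t,b^t)$. Let $t<t'\le t+1$. By (7), each of $b^t$ and $b^{t'}$ is a competitor at the other time. Thus
$$G(t')-G(t)\ge\Psi(t',b^t)-\Psi(t,b^t)\ge(t'-t)\big(g(t)-e(t)\big),$$
$$G(t')-G(t)\le\Psi(t',b^{t'})-\Psi(t,b^{t'})\le(t'-t)\big(g(t')+e(t')\big).$$
Hence $g(t')\ge g(t)-e(t)-e(t')$. Summing over the times $0,1,\dots,\lfloor t\rfloor,t$ gives
$$g(t)\ge g(0)-C\kappa^{-1}mD_0^{-\theta}.$$
Finally,
$$g(t)=\mathcal J(t,\phi^t)+\ell'\int(\partial_\ell F)\rho+\frac{m|b^t|^2L'}{L^2}=\mathcal J(t,\phi^t)+O(mD_0^{-\theta}).\qquad\square$$

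## 3. Stability of outgoing solitons

We prove Theorem C together with the following proposition, which is uniform as $v\to0$.

**Proposition 2.** There are absolute constants $C,C_1,\alpha_0>0$ with the following property. Let
$$|q|\le\alpha_0,\qquad 0<v\le1,\qquad 0<\alpha\le\alpha_0v,\qquad a_0\ge C_1\log(1/\alpha).$$
If $u$ solves (1) and $\|u(0)-e^{i\gamma_0}S_{a_0,v}\|_{H^1}\le\alpha$, then there are $C^1$ functions $a,\gamma$ such that for all $t\ge0$
$$|a(0)-a_0|+\|u(t)-e^{i\gamma(t)}S_{a(t),v}\|_{H^1}+|\dot a(t)-v|\le C\alpha.$$

*Proof of Theorem C and Proposition 2.*

**Geometry.** For Theorem C, put
$$4D_0=C_1\log(1/\alpha),\qquad 6\kappa=\min\Big\{1,\ \min_{k\neq l}\big(\tfrac12|v_k-v_l|^2-|\omega_k-\omega_l|\big)\Big\}.$$
For $\sigma\in\mathbb R^K$ with $|\sigma|\le\sigma_0$, where $\sigma_0\le\kappa$ is a small constant, set
$$A_k=v_k\cdot x-(\omega_k+\sigma_k+\tfrac12|v_k|^2)t+c_k.$$
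As in [MMT], varying the speeds of the cell boundaries will control the individual masses.

For Proposition 2 there is one soliton, with $\omega_1=\frac12$, $v_1=v$ and $x_1^0=a_0$. There is also an empty cell, to which we assign $\omega_2=\frac12$ and $v_2=0$. Take $\sigma=0$ and
$$A_1=x-\tfrac12(a_0+vt),\qquad A_2=0,\qquad D(t)=\tfrac18(a_0+vt).$$
Then $\kappa=v/8$ and $0\in\Omega_2(t)$.

In both cases, for each soliton $k$ and each $l\ne k$,
$$(A_k-A_l)(t,x_k^0+v_kt)\ge4D(t).$$
So there is $c_1>0$ such that the ball of radius $2c_1D(t)$ about $x_k^0+v_kt$ lies in $\Omega_k(t)$.

**Modulation.** By the implicit function theorem, write
$$u=\sum_kR_k+w,\qquad R_k=e^{i\gamma_k+iv_k\cdot x}Q_{\omega_k}(x-x_k),$$
with $w$ orthogonal to $iR_k$ and to $e^{i\gamma_k+iv_k\cdot x}\nabla Q_{\omega_k}(x-x_k)$. Put $R_2=0$ for the empty cell. Initially $\|w(0)\|_{H^1}+|x_k(0)-x_k^0|\le C\alpha$.

Let $n_k=2\langle R_k,w\rangle$. Assume that on $[0,T]$
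$$\|w\|_{H^1}^2+|n(t)-n(0)|\le\Lambda\alpha^2,\qquad|x_k(t)-x_k^0-v_kt|\le c_1D(t).\tag{10}$$
We will choose $\Lambda\geq 1$ large and then $\alpha_0$ small. The other constants do not depend on $\Lambda$.

The ground states decay exponentially. For $C_1$ large, all terms involving the tail of $R_k$ outside $\Omega_k$ are therefore $O(\alpha^2)$. Differentiating the orthogonality conditions gives the usual estimate
$$|\dot x_k-v_k|\le C(\|w\|_{H^1}+\alpha^2)\le C\sqrt\Lambda\,\alpha.$$
Since $\alpha/\kappa$ is small, this strictly improves the second bound in (10).

We also have
$$\int_{\Omega_k}\rho=\|R_k\|_2^2+n_k+O(\|w\|_2^2+\alpha^2).$$
Hence (6) holds with $m_k=\|R_k\|_2^2+n_k(0)$ and $m=C\Lambda\alpha^2$.

**The action.** For admissible $\phi$, let
$$\mathcal S_\sigma(t,\phi)=E(u)+\sum_k\int\phi_k\big[(\omega_k+\sigma_k+\tfrac12|v_k|^2)\rho-v_k\cdot\mathbf j\big].$$
This equals $E-\mathcal J$ for Theorem C, and $E+\frac12M-v\mathcal J$ for Proposition 2. In the second case the factor $v$ cancels $\kappa^{-1}$. In both cases Lemma 1 gives
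$$\mathcal S_\sigma(t,\phi^t)\le\mathcal S_\sigma(0,\phi^0)+C\Lambda\alpha^2D_0^{-\theta}.\tag{11}$$

Each $R_k$ is a critical point of its own boosted action, and $\phi_k=1$ on $\Omega_k$. Taylor expansion gives
$$\mathcal S_\sigma=s_\sigma+\sigma\cdot n+\mathcal Q(w)+O\big(\sigma_0\|w\|_2^2+\|w\|_{H^1}^{\min(3,p+1)}+\alpha^2\big).$$
Here $s_\sigma$ is independent of $t$ and $\phi$, and
$$\begin{aligned}\mathcal Q(w)={}&\sum_k\int\phi_k\big(\tfrac12|(\nabla-iv_k)w|^2+\omega_k|w|^2\big)+q|w(0)|^2\\&-\sum_k\int\big(|R_k|^{p-1}|w|^2+(p-1)|R_k|^{p-3}(\operatorname{Re}\bar R_kw)^2\big).\end{aligned}$$
The term containing $q$ is present only for Proposition 2.

Take a smooth partition $\chi_\infty^2+\sum\chi_k^2=1$ with gradients $O(1/D_0)$, where $\chi_k$ equals one on $B(x_k,c_1D_0/2)$ and is supported in $B(x_k,c_1D_0)$. Then
$$\mathcal Q(w)=\mathcal Q(\chi_\infty w)+\sum_k\mathcal Q(\chi_kw)+O(D_0^{-2}\|w\|_2^2).$$
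The first term is coercive, since $q$ is small and the solitons are small on $\operatorname{supp}\chi_\infty$. To the other terms we apply (5) and the orthogonality conditions. For $D_0$ large this yields, uniformly in $\phi$,
$$\mathcal Q(w)\ge c\|w\|_{H^1}^2-C|n|^2.$$

By (10), $|n(t)|\le C\alpha+\Lambda\alpha^2\le C'\alpha$. For $\sigma_0$ small, (11) now implies
$$c\|w(t)\|_{H^1}^2+\sigma\cdot(n(t)-n(0))\le C\alpha^2(1+\Lambda D_0^{-\theta}).$$

For Theorem C this holds for every $|\sigma|\le\sigma_0$. Given $t$, take $\sigma$ of length $\sigma_0$ in the direction of $n(t)-n(0)$. For Proposition 2, mass conservation says that $n_1+\|w\|_2^2$ is constant. In both cases
$$\|w(t)\|_{H^1}^2+|n(t)-n(0)|\le C_2\alpha^2(1+\Lambda D_0^{-\theta}).$$
Take $\Lambda=4C_2$, and $\alpha_0$ so small that $\Lambda D_0^{-\theta}\le1$. Then (10) is strictly improved, so it holds for all time. $\square$

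## 4. An exponentially accurate slow manifold

From now on we consider (1), with $|q|\le\varepsilon^2$. Identify $\mathbb C$ with $\mathbb R^2$ and write $J$ for multiplication by $i$. The equation becomes
$$Ju_t=\mathcal F(u):=-\tfrac12u_{xx}+q\delta_0u-|u|^2u=\tfrac12E'(u).$$
We complexify these real function spaces, extending $\langle\cdot,\cdot\rangle$, $M$, $E$ and $\mathcal F$ as polynomials.

For a small absolute constant $r>0$ and $1\le s\le5$, let
$$\mathcal D_s=\{z\in\mathbb C^3:|\operatorname{Im}a|<sr,\ |v|<4s\varepsilon,\ |\mu-1|<4s\varepsilon\},\qquad\varpi(a)=e^{-(1-40\varepsilon)|\operatorname{Re}a|}.$$
The map $z\mapsto S_z\in H^1$ is bounded and holomorphic on $\mathcal D_5$, and $|S_z(0)|\le C\varpi$. For real $a$ we have $\varpi\le C\operatorname{sech}a$ when $|a|\le1/\varepsilon$, and $\varpi\le C\zeta$ otherwise.

Constants are chosen in the order $r,c_0,\varepsilon_0$. We write $\partial_X=X\cdot\partial_z$.

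**Proposition 3.** There are holomorphic maps $U$, $X=(X_a,X_v,X_\mu)$ and $\lambda$ on $\mathcal D_4$, real for real $z$, such that
$$\|U-S_z\|_{H^1}+|X-(v,0,0)|+|\lambda-\tfrac12(\mu^2+v^2)|\le C|q|\varpi,$$
and the following hold.

1. The residual $\mathcal R=\mathcal F(U)+\lambda U-J\partial_XU$ satisfies $\|\mathcal R\|_{H^1}+\|\partial_z\mathcal R\|_{H^1}\le\zeta^3\varpi$ on $\mathcal D_3$.
2. $M(U)=2\mu$ and $\langle U-S_z,J\partial_zS_z\rangle=0$.
3. $E(U)$ is even in $a$ and in $v$, and $X_a$ is odd in $v$.
4. $E(U(0,0,1))=-\frac13+q(1-q)$.

*Proof.* Put $X^0=(v,0,0)$ and $\lambda^0=\frac12(\mu^2+v^2)$. The free soliton $S=S_z$ satisfies
$$\mathcal F(S)+\lambda^0S-J\partial_{X^0}S=q\delta_0S.\tag{12}$$
For $Y=(W,X-X^0,\lambda-\lambda^0)\in H^1\times\mathbb C^4$, define an element of $H^{-1}\times\mathbb C^4$ by
$$\mathcal G_z(Y)=\big(\mathcal F(S+W)+\lambda(S+W)-J\partial_XS,\ \ \langle W,J\partial_zS\rangle,\ \ M(S+W)-2\mu\big).$$

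Take first $q=0$ and $z=(a,0,1)$ real. The derivative of $\mathcal G_z$ at $Y=0$ is then the linearized operator $\mathcal F'(S)+\frac12$, bordered by the four independent vectors $J\partial_zS$ and $S$. The linearized operator is coercive on their orthogonal complement. By Lax–Milgram the bordered operator is invertible, uniformly in $a$.

For $r$ and $\varepsilon$ small, it follows that $\mathcal G_z$ has a local inverse on a ball of fixed radius, for every $z\in\mathcal D_5$. This inverse is uniformly Lipschitz and holomorphic in $z$. By (12), $\|\mathcal G_z(0)\|\le C|q|\varpi$.

Set $Y_{-1}=0$ and define $Y_{n+1}$ by
$$\mathcal G_z(Y_{n+1})=(J\partial_{X_n}W_n,0).$$
Let $\|f\|_s=\sup_{\mathcal D_s}\|f\|/\varpi$. If $|X-X^0|\le C\varepsilon^2$, the Cauchy estimates give
$$\|\partial_Xf\|_{s-\eta}\le\frac{C\varepsilon}\eta\|f\|_s,\qquad\|\partial_zf\|_{s-\eta}\le\frac C{\varepsilon\eta}\|f\|_s.\tag{13}$$
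The same estimates hold without the weight $\varpi$.

Take $\eta=\Lambda\varepsilon$, with $\Lambda$ a large constant, and $s_n=5-n\eta$. We claim that
$$\|Y_n-Y_{n-1}\|_{s_n}\le C_3|q|2^{-n}\qquad(0\le n\le1/\eta).$$
The case $n=0$ fixes $C_3$. Suppose the claim holds up to $n$. Then $\|Y_k\|_{s_k}\le2C_3|q|$ for $k\le n$. Write
$$\partial_{X_n}W_n-\partial_{X_{n-1}}W_{n-1}=\partial_{X_n}(W_n-W_{n-1})+\partial_{X_n-X_{n-1}}W_{n-1}.$$
By (13) and $|q|\le\varepsilon^2$, the $s_{n+1}$-norm of this expression is at most $C\Lambda^{-1}\|Y_n-Y_{n-1}\|_{s_n}$. The claim follows for $\Lambda$ large.

Stop at $n=\lfloor1/\eta\rfloor-1$ and put $(U,X,\lambda)=(S+W_n,X_n,\lambda_n)$. Then
$$\mathcal R=J(\partial_{X_{n-1}}W_{n-1}-\partial_{X_n}W_n)$$
is $O(2^{-n}\varpi)$ in $H^1$ on $\mathcal D_4$. With (13), this proves property 1 for $c_0$ small. Property 2 is built into $\mathcal G_z$.

By local uniqueness, the iteration preserves reflection and time reversal:
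$$U(-a,-v,\mu)(x)=U(a,v,\mu)(-x),\qquad U(a,-v,\mu)=\overline{U(a,v,\mu)}\qquad(z\text{ real}).$$
Under the second symmetry $X_a$ changes sign. This gives property 3.

For property 4, let
$$\varphi(x)=(1-q)\operatorname{sech}\big((1-q)|x|-b\big),\qquad\tanh b=\frac q{1-q}.$$
Direct calculation gives
$$\mathcal F(\varphi)+\tfrac12(1-q)^2\varphi=0,\qquad M(\varphi)=2,\qquad E(\varphi)=-\tfrac13\big((1-q)^3+q^3\big).$$
The function $\varphi$ is real, even and $O(q)$-close to $\operatorname{sech}$. So, with $X=0$, it gives the small solution of $\mathcal G_{(0,0,1)}(Y)=0$. By induction every $Y_n$, $n\geq0$, takes this value at $(0,0,1)$. Hence $U(0,0,1)=\varphi$. $\square$

### The effective Hamiltonian

Define $h(z)=E(U(z))+\mu-\frac23$. Expand $E$ at $S_z$. By (12) and property 2, the linear term is $O(q^2\varpi^2)$. Thus on $\mathcal D_4$
$$h=\mu v^2+q\mu^2\operatorname{sech}^2(\mu a)+\big(\mu-\tfrac13\mu^3-\tfrac23\big)+O(q^2\varpi^2).\tag{14}$$
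In particular $|\partial_zh|\le C\varepsilon$ on $\mathcal D_3$.

Now pair $\mathcal R$ in turn with $JU$, $\partial_XU$ and $\partial_aU$. Using $M(U)=2\mu$ and $\langle J\partial_vU,\partial_aU\rangle=-1+O(\varepsilon)$, we get
$$X_\mu=O(\zeta^3\varpi),\qquad\partial_Xh=O(\zeta^3\varpi),\qquad X_v=-\tfrac12(1+O(\varepsilon))\partial_ah+O(\zeta^3).$$

Let $\mathcal V(a)=h(a,0,1)$. For real $z\in\mathcal D_1$ with $\mu=1$, the symmetries and the Cauchy estimates give
$$\begin{gathered}h=(1+O(\varepsilon))v^2+\mathcal V(a),\qquad\mathcal V(a)=(1+O(q))\,q\operatorname{sech}^2a+O(\zeta^2),\\ X_a=(1+O(\varepsilon))v,\qquad X_v=(1+O(\varepsilon))\,q\operatorname{sech}^2a\tanh a+O(\zeta^2).\end{gathered}\tag{15}$$
Here we used that the $a$-derivative of the error in (14) is odd in $a$, and is therefore $O(q^2\varpi^2|\tanh a|)$. The same fact and property 4 show that, for $q>0$,
$$\max\mathcal V=\mathcal V(0)=q(1-q),\qquad\mathcal V(0)-\mathcal V(a)\le Cqa^2.\tag{16}$$

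## 5. An almost conserved norm for the radiation

Let
$$(T_1,T_2,T_3,T_4)=(\partial_aU,\partial_vU,\partial_\mu U,JU).$$
On $\mathcal D_3$ these vectors differ by $O(\varepsilon)$ in $H^1$ from the corresponding vectors for $S_z$. Their $z$-derivatives are bounded. Both facts follow from (13) and $|q|\le\varepsilon^2$.

Put
$$\mathcal L(z)=\mathcal F'(U)+\lambda+\Lambda_0\sum_k\langle\,\cdot\,,JT_k\rangle JT_k.$$
For a large absolute constant $\Lambda_0$ and real $z$, the coercivity recalled in §1.4 gives
$$\langle\mathcal Lw,w\rangle\ge c\|w\|_{H^1}^2\qquad\text{for all }w\in H^1.$$

Write $\mathcal L=H+V(z)$, where $H=-\frac12\partial_x^2+q\delta_0+\frac12$ is self-adjoint and positive. The operator $V(z)$ is bounded on $L^2$ and holomorphic in $z$. Let $G=-J\mathcal L$ and $G_0=-JH$. In this section, operator norms are taken on $L^2$.

**Lemma 4.** There is a uniformly bounded holomorphic family of operators $\mathcal I(z)$ on $\mathcal D_2$, real for real $z$ and preserving the domain of $H$, such that
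$$\|\partial_X\mathcal I-[G,\mathcal I]\|\le\zeta,\qquad\langle J\mathcal I(z)w,w\rangle\ge c\|w\|_2^2\quad(z,w\text{ real}).$$

*Proof.* **Resolvent bounds.** For real $z$ and $s$, we have $s-G=J(\mathcal L-sJ)$. By Lax–Milgram its inverse is bounded uniformly in $s$. For large $|s|$ we use instead $\|(s-G_0)^{-1}\|\le1/|s|$ and the boundedness of $V$.

Also, $\|V(z)-V(\operatorname{Re}z)\|$ is as small as we wish when $r$, and then $\varepsilon$, are small. Hence
$$\|(s-G(z)+B)^{-1}\|\le\frac C{1+|s|}\qquad(s\in\mathbb R,\ z\in\mathcal D_3,\ \|B\|\le c).\tag{17}$$

**The associated complex structure.** Suppose $P$ is bounded and $G'=G_0+P$ has no real spectrum. Set
$$\mathcal I[G']=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}(s-G')^{-1}ds=-J+\frac1\pi\int_{\mathbb R}(s-G')^{-1}P(s-G_0)^{-1}ds.$$
The principal value is a strong limit, and the last integral converges in norm. The operator $\mathcal I[G']$ commutes with $G'$ and is holomorphic in $P$. On the set in (17) it is uniformly bounded and Lipschitz in $B$.

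We claim that $\mathcal I[G']^2=-1$ for the operators in (17). For small skew-adjoint $P$ this follows from the spectral theorem. By analytic continuation it holds on the whole connected component of $P=0$. That component contains the operators in (17), because $H+\tau V(z)$ is coercive for real $z$ and $0\le\tau\le1$.

**Positivity.** Let $z$ be real and $y_s=(s-G)^{-1}w$. Then $\langle Jy_s,w\rangle=\langle\mathcal Ly_s,y_s\rangle$. The resolvent identity gives $\|H^{1/2}(s-G_0)^{-1}w\|_2\le C\|y_s\|_{H^1}$. Therefore
$$\langle J\mathcal I[G]w,w\rangle\ge c\int_{\mathbb R}\langle H(s^2+H^2)^{-1}w,w\rangle\,ds=c\pi\|w\|_2^2.\tag{18}$$

**Iteration.** Define
$$B_0=0,\qquad\mathcal I_n=\mathcal I[G-B_n],\qquad B_{n+1}=-\tfrac12(\partial_X\mathcal I_n)\mathcal I_n.$$
Since $\mathcal I_n^2=-1$, we have $[B_{n+1},\mathcal I_n]=\partial_X\mathcal I_n$. Also $[G,\mathcal I_n]=[B_n,\mathcal I_n]$. Thus
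$$\partial_X\mathcal I_n-[G,\mathcal I_n]=[B_{n+1}-B_n,\mathcal I_n].$$

Take $\eta=\Lambda\varepsilon$ and estimate $B_n$ on $\mathcal D_{3-n\eta}$. By (13) and the Lipschitz bound,
$$\|B_1\|\le C/\Lambda,\qquad\|B_{n+1}-B_n\|\le(C/\Lambda)\|B_n-B_{n-1}\|.$$
For $\Lambda$ large the differences decrease at least like $2^{-n}$, and $\|B_n\|\le2C/\Lambda$. So (17) remains applicable, and the positivity (18) persists for $\mathcal I_n$.

Take $\mathcal I=\mathcal I_n$ with $n=\lfloor1/\eta\rfloor-1$, and decrease $c_0$ if necessary. $\square$

## 6. Modulation estimates and the proof of Theorem B

The matrix $\langle JT_k,T_l\rangle$ is uniformly invertible, because the free soliton manifold is symplectic. A solution near the family $e^{J\gamma}U(z)$ therefore has a locally unique decomposition
$$u=e^{J\gamma}(U(z)+w),\qquad\langle w,JT_k\rangle=0\quad(1\le k\le4),$$
with $C^1$ parameters. We work on a time interval where $z\in\mathcal D_1$ and $\|w\|_{H^1}\le\varepsilon$. Put
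$$\beta=(\dot z-X,\ \dot\gamma-\lambda),\qquad N=\langle J\mathcal I(z)w,w\rangle\asymp\|w\|_2^2.$$

The finite-rank term of $\mathcal L$ vanishes on $w$. Hence
$$Jw_t=\mathcal Lw+f,\qquad f=\mathcal R+\mathcal N(w)+\beta_4w-\sum_k\beta_kJT_k,$$
where the nonlinear remainder satisfies $|\mathcal N(w)|\le C|w|^2$ pointwise.

**The parameters.** Differentiate the definition of $\mathcal R$ in $z$, and use gauge invariance for $k=4$. This gives
$$(\mathcal F'(U)+\lambda)T_k-J\partial_XT_k\in\operatorname{span}\{JT_l\}+O_{L^2}(\zeta^3\varpi).$$
When we differentiate $\langle Jw,T_k\rangle=0$ in time, the terms linear in $w$ therefore cancel up to this error. What remains is
$$\langle f,T_k\rangle=O(\zeta^3\varpi+|\beta|\|w\|_2).$$
Inverting the matrix $\langle JT_k,T_l\rangle$, we obtain
$$|\beta|\le C(N+\zeta^3\varpi).\tag{19}$$

**The $L^2$ norm.** Since $\langle Jy,Gy'\rangle=-\langle JGy,y'\rangle$, we have
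$$\dot N=\big\langle J(\partial_{\dot z}\mathcal I-[G,\mathcal I])w,w\big\rangle+O(\|f\|_2\|w\|_2).$$
To justify this for $w\in H^1$, apply $(1+\tau H)^{-1}$ to $w$ and let $\tau\to0$. The limit can be taken because $[G_0,\mathcal I]$ is bounded.

Now use Lemma 4, (19) and the Cauchy estimate $\|\partial_z\mathcal I\|\le C/\varepsilon$. We get
$$|\dot N|\le C(\zeta+\|w\|_{H^1})N+C\zeta^3\varpi.\tag{20}$$

**The $H^1$ norm.** Orthogonality gives $M(u)=2\mu+\|w\|_2^2$ and $\langle\mathcal F(U),w\rangle=\langle\mathcal R,w\rangle$. Hence
$$E(u)+\tfrac12M(u)-\tfrac23=h(z)+\tfrac12\|w_x\|_2^2+q|w(t,0)|^2+O(N+\zeta^3\varpi).\tag{21}$$
The left side is conserved. By (19) and the bounds on $\partial_Xh$ and $\partial_zh$,
$$\Big|\frac d{dt}h(z)\Big|\le C(\varepsilon N+\zeta^3\varpi).$$
Writing $\varpi_t=\varpi(a(t))$, we conclude that
$$\begin{aligned}\|w(t)\|_{H^1}^2+|h(z(t))-h(z(0))|\le C\Big(&\|w(0)\|_{H^1}^2+N(t)+\zeta^3(\varpi_0+\varpi_t)\\&+\int_0^t(\varepsilon N(s)+\zeta^3\varpi_s)\,ds\Big).\end{aligned}\tag{22}$$

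*Proof of Theorem B.* Initially $\|w\|_{H^1}+|z-(a_0,v_0,1)|\le C\alpha$. Assume that $z\in\mathcal D_1$ and $\|w\|_{H^1}\le\alpha^{2/3}$ up to a time $t\le\alpha^{-2/3}$.

The time integral of the coefficient of $N$ in (20) is then bounded. So $N\le C(\alpha^2+\zeta^3t)\le C\alpha^2$. Estimates (19) and (22) give the asserted bounds.

In particular $\|w\|_{H^1}^2\le C\varepsilon\alpha^{4/3}$, which improves the assumption on $w$. Mass conservation gives $|\mu-1|\le C\alpha$. Finally, (14) and the bound on the change of $h$ give $|v|\le3\varepsilon$. The assumptions therefore persist up to time $\alpha^{-2/3}$. $\square$

## 7. Proof of Theorem A

We use the decomposition of Section 6. Initially
$$\|w(0)\|_{H^1}+|z(0)-(a_0,v_0,1)|\le C|q|\varpi(a_0)\le C\alpha.$$
We have $\mu=1-\frac12\|w\|_2^2$, and the left side of (21) equals $\mathcal E$. Below, $o(\cdot)$ refers to $\varepsilon\to0$, uniformly in the other parameters.

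**Step 1: the shape of the orbit.** Consider an initial time interval on which $\|w\|_{H^1}\le\alpha^{2/3}$. Note that $\alpha^{2/3}=o(\nu)$. By (15), (19) and (21),
$$\begin{gathered}\mathcal E=(1+O(\varepsilon))v^2+\mathcal V(a)+o(\nu^2),\qquad\dot a=(1+O(\varepsilon))v+o(\nu^2),\\ \dot v=(1+O(\varepsilon))\,q\operatorname{sech}^2a\tanh a+o(\nu^2).\end{gathered}$$
In particular $|v|\le2\varepsilon$, so $z$ remains in $\mathcal D_1$.

*Case $\mathcal E>q(1-q)$.* This includes all $q\le0$. By (15) and (16), $\mathcal E-\sup\mathcal V\ge(1-o(1))\nu^2$. So $v$ and $\dot a$ keep the sign of $v_0$, and $|\dot a|\ge\nu/4$.

*Case $\mathcal E<q(1-q)$.* Here $q>\nu^2$ and $\mathcal V(0)-\mathcal V(a)\ge\nu^2/2$. By (16), $|a|\ge c\nu/\sqrt q$. Thus $a$ keeps the sign of $a_0$, which we may take to be positive.

Whenever $|v|\le\nu/2$, the energy relation gives $q\operatorname{sech}^2a\ge\nu^2/3$. Treating $a\ge1$ and $a\le1$ separately, we find that at such times
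$$\dot v\ge c\min(\nu^2,\nu\sqrt q)=c\nu^2.$$
So the band $|v|\le\nu/2$ is crossed at most once, upwards, in a time at most $C/\nu$. Before the crossing $\dot a\le-\nu/4$, and after it $\dot a\ge\nu/4$.

In both cases the orbit thus consists of an inward stage, a turning stage and an outward stage. The first two may be absent.

Put $A=\max(C_1,10)\log(1/\alpha)$, with $C_1$ from Proposition 2. For $|a|\ge A$ we have $\varpi\le\alpha^9$ and $|v|>\nu/2$. In particular the turning stage lies in $|a|<A$.

**Step 2: the approach.** Suppose that $|a(0)|>A$ and $a(0)v(0)<0$. As long as $|a|\ge A$ and Step 1 applies,
$$\varpi_s\le\varpi_te^{-\nu(t-s)/8}\qquad(s\le t).$$
The coefficient of $N$ in (20) is $o(\nu)$, and $N(0)\le C\varpi_0$. Gronwall's inequality gives $N(t)\le C\varpi_t$. Then (22) gives
$$\|w(t)\|_{H^1}^2\le C\nu^{-1}\varpi_t\le\alpha^3.$$
So Step 1 remains valid until the time $t_1$ at which $|a|=A$, however large $|a_0|$ is.

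In all other cases put $t_1=0$. Either way, $\|w\|_{H^1}\le C\alpha$ on $[0,t_1]$.

**Step 3: the interaction.** Apply Theorem B from time $t_1$, with $C\alpha$ in place of $\alpha$. For $0\le t-t_1\le c\alpha^{-2/3}$ we get
$$\|w(t)\|_{H^1}^2\le C\alpha^2(1+\varepsilon(t-t_1))=o(\alpha^{4/3}).$$
Hence Step 1 applies on this interval.

Let $T$ be the first time at which $|a|\ge A$ and $av>0$. By Step 1 and $\nu\ge\alpha^{3/5}$,
$$T-t_1\le CA/\nu=o(\alpha^{-2/3}).$$
Therefore $\|w\|_{H^1}\le C\alpha_*$ on $[0,T]$. Proposition 3, (14) and (21) now give the first estimate of Theorem A on $[0,T]$.

**Step 4: the escape.** By Step 1, $v(T)$ has the sign of $v_\infty$. Since $|a(T)|\ge A$, we have $|v(T)^2-\mathcal E|\le C\alpha_*^2$. So
$$|v(T)-v_\infty|\le C\alpha_*^2/\nu\le C\alpha_*,$$
and therefore
$$\|u(T)-e^{i\gamma(T)}S_{a(T),v_\infty}\|_{H^1}\le C\alpha_*.$$

Moreover $\alpha_*=o(|v_\infty|)$ and $|a(T)|\ge C_1\log(1/\alpha_*)$. After a reflection in $x$ if necessary, Proposition 2 applies from time $T$. It gives the second estimate of Theorem A.

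For $t>T$, take $a$ and $\gamma$ from that proposition and set $v=v_\infty$. Since $|a(t)|\ge A-1$, the first estimate holds for these times as well. $\square$

## References

[BM] D. Bambusi, A. Maspero, *Freezing of energy of a soliton in an external potential*, Comm. Math. Phys. 344 (2016); arXiv:1503.08608.

[C] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS, 2003.

[CM] S. Cuccagna, M. Maeda, *On weak interaction between a ground state and a non-trapping potential*, J. Differential Equations 256 (2014).

[CN] M. Caliaro, D. Noja, *Confinement and orbital stability of solitons of the NLS equation on metric graphs*, arXiv:2603.09775.

[DP] P. Deift, J. Park, *Long-time asymptotics for solutions of the NLS equation with a delta potential and even initial data*, Int. Math. Res. Not. (2011).

[FGJS] J. Fröhlich, S. Gustafson, B. L. G. Jonsson, I. M. Sigal, *Solitary wave dynamics in an external potential*, Comm. Math. Phys. 250 (2004).

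[G] G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990).

[GHW] R. Goodman, P. Holmes, M. Weinstein, *Strong NLS soliton–defect interactions*, Physica D 192 (2004).

[HZ] J. Holmer, M. Zworski, *Slow soliton interaction with delta impurities*, J. Mod. Dyn. 1 (2007); arXiv:math/0702465.

[JP] A. Joye, C.-E. Pfister, *Superadiabatic evolution and adiabatic transition probability between two nondegenerate levels isolated in the spectrum*, J. Math. Phys. 34 (1993).

[K] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).

[KT] H. Koch, D. Tataru, *Multisolitons for the cubic NLS in 1-d and their stability*, Publ. Math. IHÉS (2024).

[LW] S. Le Coz, Z. Wang, *Stability of the multi-solitons of the modified Korteweg–de Vries equation*, arXiv:2010.00814.

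[Ma] R. S. MacKay, *Slow manifolds*, in *Energy Localisation and Transfer*, World Scientific, 2004.

[MM] Y. Martel, F. Merle, *Multi solitary waves for nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 23 (2006).

[MMT] Y. Martel, F. Merle, T.-P. Tsai, *Stability in $H^1$ of the sum of K solitary waves for some nonlinear Schrödinger equations*, Duke Math. J. 133 (2006).

[Nei] A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[Nen] G. Nenciu, *Linear adiabatic theory. Exponential estimates*, Comm. Math. Phys. 152 (1993).

[P] G. Perelman, *Asymptotic stability of multi-soliton solutions for nonlinear Schrödinger equations*, Comm. Partial Differential Equations 29 (2004).

[RSS] I. Rodnianski, W. Schlag, A. Soffer, *Asymptotic stability of N-soliton states of NLS*, preprint, 2003.

[W] M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985).
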